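\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\Nre}{N_{\rm re}}
\newcommand{\Nnr}{N_{\rm nr}}

\title{Non-real transmission eigenvalues and Lidskii's theorem.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the interior transmission problem has infinitely many non-real eigenvalues for media without any symmetry. On an arbitrary bounded Lipschitz domain this holds for almost every constant index of refraction, and for almost every multiple $tn>1$ of a given $C^1$ index $n$. For star-shaped media we obtain explicit sufficient conditions and separate Weyl laws for the real and the non-real eigenvalues. The proof shows that the real eigenvalues are too few to account for a trace computed by Lidskii's theorem.
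\end{abstract}

\section{Introduction}

The interior transmission problem entered inverse scattering theory with the papers \cite{Ki, CM}. Given a bounded domain $D\subset\R^d$ and a real index of refraction $n$, one calls $\lambda=k^2\neq0$ a transmission eigenvalue if
\begin{equation}\label{itp}
(\Delta+\lambda n)u=0\;,\quad (\Delta+\lambda)v=0 \ \mbox{ in } D\;,\quad u-v\in H^2_0(D)
\end{equation}
has a non zero solution $(u,v)\in L^2(D)^2$. The coefficients are real, but the problem is not selfadjoint. Put
$$
W_\pm(n)=c_d\int_D(n^{d/2}\pm1)\,dx\;,\qquad c_d=(2\pi)^{-d}\,|\{|\xi|\le1\}|\;.
$$
When $n>1$, real eigenvalues exist \cite{PS, CGH}, and at least $(W_-+o(1))r^{d/2}$ of them lie below $r$ \cite{SS, LV}. For smooth data, the number of all eigenvalues with $|\lambda|\le r$ is equivalent to $W_+r^{d/2}$ \cite{Ro, PV, NN}.

These results do not say whether the gap between $W_-$ and $W_+$ is filled by real or by non-real eigenvalues. The existence of non-real eigenvalues for general media is a well known open problem, see \cite{CCH1, CCH2}. The existence proofs known to us separate variables. They treat an interval \cite{Sy}, or a disc or a ball with a radial index \cite{CCG, LC, CLM, PSt}. For other shapes, Pieronek and Kleefeld \cite{PK} conjectured from computations that conjugate pairs of non-real eigenvalues correspond to the Dirichlet eigenvalues of $D$.

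We prove two results, valid in every dimension.
\begin{itemize}
\item For any bounded Lipschitz domain, any positive $n\in C^1(\overline D)$ and almost every $t>1/\min n$, the non-real eigenvalues of the index $tn$ have positive upper density in the spectrum (Theorem \ref{ThGen}).
\item For a star-shaped domain, the exceptions can be described. There are none if $n$ is non constant and non increasing along rays, and none for homogeneous convex polygons. The real eigenvalues then obey the Weyl law with constant $W_-$. For smooth data the non-real ones are asymptotically twice as numerous as the Dirichlet eigenvalues (Theorem \ref{ThStar}).
\end{itemize}
We do not prove that every medium has non-real eigenvalues. This is false for $d=1$, and for $d\ge2$ we do not know whether the exceptional null set is empty.

From now on $D$ is a bounded Lipschitz domain and $n$ is the restriction to $\overline D$ of a real $C^1$ function. In Sections 1--3 we assume $n>1$ on $\overline D$ and put $m=1/(n-1)$. Following \cite{RS}, we take $w=u-v$ as the unknown. Then (\ref{itp}) says that $w$ is in the kernel of the form
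\begin{equation}\label{pencil}
L_\lambda(w,\phi)=\int_D m\,(\Delta+\lambda)w\,(\Delta+\lambda)\bar\phi+\lambda\int_D(\Delta+\lambda)w\;\bar\phi
\end{equation}
on $H^2_0(D)$, and one recovers $u=-\lambda^{-1}m(\Delta+\lambda)w$. This is a quadratic pencil with symbol
\begin{equation}\label{symbol}
\ell_\lambda(x,\xi)=m\,(|\xi|^2-\lambda)(|\xi|^2-n\lambda)\;.
\end{equation}
Its eigenvalues $\lambda_j$ are repeated according to their algebraic multiplicity \cite{Ma}. We write $\Nre(r)$ and $\Nnr(r)$ for the numbers of real and of non-real $\lambda_j$ with $|\lambda_j|\le r$. For a Hermitian form $q$ we write $q(w)=q(w,w)$, and $\ind q$ is the largest dimension of a subspace on which $q$ is negative definite.

Our method comes from Chanillo, Helffer and Laptev \cite{CHL}. They linearize a quadratic pencil, apply Lidskii's theorem, and control the traces by scaling and by the Cauchy-Schwarz inequality. Semiclassical versions of this idea were used in \cite{HRW} and, to produce transmission eigenvalues, in \cite{HKOP1}. Those arguments show that the spectrum is not empty. To leave the real axis we need in addition an \emph{upper} bound on the number of real eigenvalues, and this is the new point. It rests on two classical devices: monotonicity under dilations, as in the work of Lax and Phillips on star-shaped obstacles \cite{LP}, and averaging over a coupling constant.

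\section{A criterion derived from Lidskii's theorem}

We use the following result (see \cite{Si}).
\begin{theorem}[Lidskii]
The trace of a trace class operator is the sum of its eigenvalues, repeated according to their algebraic multiplicity.
\end{theorem}

For $\lambda\le0$ we have
$$
L_\lambda(w)=\int_D m|(\Delta+\lambda)w|^2+|\lambda|\,\|\nabla w\|^2+\lambda^2\|w\|^2\;,
$$
so the real eigenvalues are positive. Let $\tau\ge1$ and $h=\tau^{-1/2}$, and take $L_{-\tau}$ as the scalar product of $H^2_0(D)$. Define selfadjoint operators $B$ and $A\ge0$, depending on $\tau$, by
$$
L_{\tau(z-1)}(w,\phi)=L_{-\tau}\big((I-2zB+z^2A)w,\phi\big)\;,
$$
and put, as in \cite{CHL},
$$
\mathcal D=\begin{pmatrix}2B&A^{1/2}\\-A^{1/2}&0\end{pmatrix}\;.
$$
The pencil $I-2zB+z^2A$ is a Schur complement of $I-z\mathcal D$. Hence the non zero eigenvalues of $\mathcal D$ are the numbers $\tau/(\lambda_j+\tau)$, with the same multiplicities.

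\begin{lemma}\label{apriori}
There is a constant $C$ such that the singular values of $B$, $A$ and $A^{1/2}$ satisfy
\begin{equation}\label{sv}
s_j\le C(1+h^2j^{2/d})^{-1}\;.
\end{equation}
Moreover $\Nre(r)+\Nnr(r)\le Cr^{d/2}$, and $\re\lambda_j\ge-C$ for all $j$.
\end{lemma}
{\bf Proof}.\\
The form $h^4L_{-\tau}(w)$ is uniformly equivalent to $\|(1-h^2\Delta)w\|^2$. For this norm the embedding $\iota:H^2_0(D)\to L^2(D)$ satisfies (\ref{sv}), by comparison with periodic functions on a cube. Now $A=\iota^*mn\,\iota$ and $B=\iota^*T+T^*\iota$, with $T$ uniformly bounded. This gives (\ref{sv}). Weyl's inequality between products of eigenvalues and of singular values, applied to $\mathcal D$ with $\tau=1$, gives the bound on the counting functions.

If $\lambda_j$ is not real and $w$ is an eigenvector, then $\lambda_j$ and $\bar\lambda_j$ are the two roots of the real polynomial $\lambda\mapsto L_\lambda(w)$. Therefore
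$$
2\re\lambda_j\int_D mn|w|^2=\int_D(1+2m)|\nabla w|^2+2\re\int_D\bar w\,\nabla m\cdot\nabla w\ge-C\|w\|^2\;.
$$
\hfill$\Box$

We fix $p=d+1$ and $\gamma=p\int_0^\infty s^{d/2}(1+s)^{-p-1}ds$. For smooth data the next statement follows from the Weyl law quoted above. We give a proof that needs no smoothness.

\begin{proposition}\label{trace}
We have
$$
\lim_{\tau\to+\infty}\tau^{-d/2}\sum_j\Big(\frac\tau{\lambda_j+\tau}\Big)^p=\gamma\,W_+(n)\;.
$$
\end{proposition}
{\bf Proof}.\\
By (\ref{sv}), $B$ and $A^{1/2}$ belong to the Schatten class $\mathcal C_{p/2}$. By Lidskii's theorem the sum equals $\Tr\mathcal D^p$. Put $K(z)=2zB-z^2A$, and let $[z^p]$ denote the coefficient of $z^p$. Then
\begin{equation}\label{words}
\Tr\mathcal D^p=p\,[z^p]\sum_{p/2\le k\le p}\frac1k\Tr K(z)^k\;.
\end{equation}
For operators of finite rank, this follows by taking logarithms in the identity $\det(I-z\mathcal D)=\det(I-K(z))$. Both sides of (\ref{words}) are continuous in $(B,A^{1/2})\in\mathcal C_{p/2}\times\mathcal C_{p/2}$, so it holds in general.

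For real $z$ the operator $K(z)$ is selfadjoint. The number of eigenvalues of $\pm K(z)$ larger than $s>0$ is the index of the form
$$
sL_{-\tau}\mp(L_{-\tau}-L_{\tau(z-1)})\;.
$$
By Lemma \ref{Weyl} this number is $(2\pi h)^{-d}(|\{\pm\sigma_z>s\}|+o(1))$, where
$$
\sigma_z=1-\frac{\ell_{z-1}}{\ell_{-1}}=1-(1-zy_1)(1-zy_2)\;,\quad y_1=\frac1{|\xi|^2+1}\;,\quad y_2=\frac n{|\xi|^2+n}\;.
$$
By (\ref{sv}) it is at most $Ch^{-d}s^{-d/2}$, and it vanishes for $s>C$. Dominated convergence gives, for $k>d/2$,
$$
(2\pi h)^d\Tr K(z)^k\longrightarrow\iint_{D\times\R^d}\sigma_z^k\,dx\,d\xi\;.
$$
Both sides are polynomials in $z$ of degree at most $2k$, so the coefficients converge. The scalar case of (\ref{words}) reads $p[z^p]\sum_k\sigma_z^k/k=y_1^p+y_2^p$. Finally $(2\pi)^{-d}\iint(y_1^p+y_2^p)\,dx\,d\xi=\gamma W_+(n)$.\hfill$\Box$\\

The contribution of the real eigenvalues to this trace is
\begin{equation}\label{Sigma}
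\Sigma(\tau)=\tau^{-d/2}\sum_{\lambda_j\in\R}\Big(\frac\tau{\lambda_j+\tau}\Big)^p=p\,\tau^{p-d/2}\int_0^\infty\frac{\Nre(r)\,dr}{(r+\tau)^{p+1}}\;.
\end{equation}

\begin{corollary}[Trace criterion]\label{criterion}
If $\liminf_{\tau\to\infty}\Sigma(\tau)<\gamma W_+(n)$, then
$$\limsup_{r\to\infty} r^{-d/2}\Nnr(r)>0\;.$$
If $\limsup_{\tau\to\infty}\Sigma(\tau)<\gamma W_+(n)$, then $\liminf_{r\to\infty} r^{-d/2}\Nnr(r)>0$.
\end{corollary}
{\bf Proof}.\\
For large $\tau$, Lemma \ref{apriori} gives $|\lambda_j+\tau|\ge c(|\lambda_j|+\tau)$. We split the non-real eigenvalues at $|\lambda_j|=\Lambda\tau$ and use the upper bound on $\Nnr$. This gives, for every $\Lambda\ge1$,
$$
\gamma W_+(n)-\Sigma(\tau)-o(1)\le C\tau^{-d/2}\Nnr(\Lambda\tau)+C\Lambda^{d/2-p}\;.
$$
It remains to take $\Lambda$ large.\hfill$\Box$

\section{Application of the criterion to star-shaped media}

\begin{theorem}\label{ThStar}
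Let $n>1$ on $\overline D$, and assume one of the following.
\begin{enumerate}
\item[(i)] $D$ is star-shaped with respect to $0$, and $x\cdot\nabla n$ is non positive and not identically zero.
\item[(ii)] $D$ is star-shaped with respect to every point of a ball, and $n$ is a constant which is not a quotient of two Dirichlet eigenvalues of $D$.
\item[(iii)] $D$ is a plane polygon, star-shaped with respect to every point of a disc, and $n$ is any constant.
\end{enumerate}
Then, as $r\to\infty$,
$$
\Nre(r)\sim W_-(n)\,r^{d/2}\;,\qquad C^{-1}r^{d/2}\le\Nnr(r)\le Cr^{d/2}\;.
$$
If moreover $\partial D$ and $n$ are $C^\infty$, then $\Nnr(r)\sim2c_d|D|\,r^{d/2}$.
\end{theorem}
{\bf Proof}.\\
Let $\lambda>0$ be an eigenvalue, let $w\ne0$ be in the kernel of $L_\lambda$, and let $L'_\lambda=\partial_\lambda L_\lambda$. The main step is to prove
\begin{equation}\label{definite}
L'_\lambda(w)<0\;.
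\end{equation}
Take the origin at a centre of $D$. For $s\ge0$ the function $w_s(x)=w(e^sx)$ belongs to $H^2_0(D)$, and $\|w_s-w\|_{L^2}=O(s)$. Since $w$ is in the kernel, G\aa rding's inequality gives
\begin{equation}\label{garding}
L_\lambda(w_s)=L_\lambda(w_s-w)\ge c\,\|w_s-w\|_{H^2}^2-Cs^2\;.
\end{equation}
On the other hand, by scaling,
$$
L_\lambda(w_s)=e^{(4-d)s}L^{(s)}_{\lambda e^{-2s}}(w)\;,
$$
where $L^{(s)}$ is the form associated with the index $n(e^{-s}x)$. By (\ref{garding}) the derivative at $s=0$ is non negative, that is
\begin{equation}\label{rellich}
-2\lambda L'_\lambda(w)+\lambda^2\int_D(x\cdot\nabla n)|u|^2\ge0\;.
\end{equation}
In case (i) the integral is negative. Indeed $u\not\equiv0$, and by unique continuation $u$ cannot vanish on an open set. This proves (\ref{definite}).

Now let $n$ be constant. Then (\ref{rellich}) gives $L'_\lambda(w)\le0$. Suppose that equality holds. Since $L_\lambda(w_s)$ is smooth in $s$, it is $O(s^2)$. By (\ref{garding}), $(w_s-w)/s$ is bounded in $H^2_0(D)$, and so $x\cdot\nabla w\in H^2_0(D)$. The same argument applies to every centre $x_0$ in a ball, and gives $(x-x_0)\cdot\nabla w\in H^2_0(D)$. Thus $\partial_kw\in H^2_0(D)$ for all $k$, and $\Delta w\in H^1_0(D)$. It follows that $u$ and $v$ belong to $H^1_0(D)$. Neither of them is zero, since a compactly supported solution of a Helmholtz equation vanishes. So they are Dirichlet eigenfunctions with eigenvalues $n\lambda$ and $\lambda$, which is excluded in case (ii).

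In case (iii) we expand these eigenfunctions at a vertex of opening $\omega\neq\pi$. In polar coordinates, with $\nu_j=j\pi/\omega$,
$$
u=\sum_{j\ge1}u_jJ_{\nu_j}(\sqrt{n\lambda}\,\rho)\sin\nu_j\theta\;,\qquad v=\sum_{j\ge1}v_jJ_{\nu_j}(\sqrt\lambda\,\rho)\sin\nu_j\theta\;.
$$
Their normal derivatives agree on both sides of the angle. Adding and subtracting the two identities, we get
$$
\sum\nu_j\big(u_jJ_{\nu_j}(\sqrt{n\lambda}\,\rho)-v_jJ_{\nu_j}(\sqrt\lambda\,\rho)\big)=0\;,
$$
separately for the sum over even $j$ and the sum over odd $j$. Let $j$ be the first index with $(u_j,v_j)\ne0$. The later terms of the same parity contain only the powers $\rho^{\nu_j+2\pi l/\omega+2i}$ with $l\ge1$ and $i\ge0$. None of these is $\rho^{\nu_j}$ or $\rho^{\nu_j+2}$, because $\omega\notin\pi\mathbb N$. The coefficients of $\rho^{\nu_j}$ and $\rho^{\nu_j+2}$ then give $u_jn^{\nu_j/2}=v_j=u_jn^{\nu_j/2+1}$. This is impossible, and (\ref{definite}) is proved in all cases.

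A Jordan chain starting at $w$ would give $L_\lambda(w_1,\cdot)+L'_\lambda(w,\cdot)=0$ for some $w_1$, and hence $L'_\lambda(w)=0$. So the multiplicity of $\lambda$ is the dimension of the kernel. By (\ref{definite}) and first order perturbation theory, $\ind L_\lambda$ increases by exactly this dimension when $\lambda$ crosses the eigenvalue. Thus $\Nre(r)=\ind L_r$ whenever $r$ is not an eigenvalue. Lemma \ref{Weyl} and (\ref{symbol}) give $\Nre(r)\sim W_-r^{d/2}$. Hence $\Sigma(\tau)\to\gamma W_-<\gamma W_+$, and Corollary \ref{criterion} applies.

For smooth data it is proved in \cite{HKOP2} that all but finitely many eigenvalues lie in a parabolic neighbourhood of $\R_+$. In particular $\arg\lambda_j\to0$. We may therefore replace $\lambda_j$ by $|\lambda_j|$ in Proposition \ref{trace}, and we obtain
$$
\tau^{-d/2}\sum_{\lambda_j\notin\R}\Big(\frac\tau{|\lambda_j|+\tau}\Big)^p\longrightarrow\gamma(W_+-W_-)=2\gamma c_d|D|\;.
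$$
The Hardy-Littlewood Tauberian theorem gives the last statement.\hfill$\Box$

\section{The tools for general media}

On a general domain we have no substitute for (\ref{definite}), and $\ind L_\lambda$ might jump in both directions. We shall count the jumps on average over the indices $tn$. In this section and the next, $n$ is only assumed positive, and $n_0=\min_{\overline D}n$. We need four tools:
\begin{enumerate}
\item monotonicity in two separate spectral parameters,
\item a formula for the mean number of real eigenvalues,
\item a selfadjoint operator obtained by freezing one parameter,
\item a local version of the scaling inequality (\ref{rellich}).
\end{enumerate}

\paragraph{Monotonicity.}
For $0<a<n_0b$ we consider on $H^2_0(D)$ the form
$$
Q_{a,b}(w)=\int_D\frac{|(\Delta+a)w|^2}{bn-a}+\int_D(\Delta+a)w\;\bar w\;.
$$
The pencil (\ref{pencil}) for the index $tn$ is $\lambda Q_{\lambda,t\lambda}$. To each $w$ we associate
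\begin{equation}\label{uv}
u=-\frac{(\Delta+a)w}{bn-a}\;,\qquad v=u-w=-\frac{(\Delta+bn)w}{bn-a}\;.
\end{equation}
Then $w$ is in the kernel of $Q_{a,b}$ if and only if $(\Delta+bn)u=0$ and $(\Delta+a)v=0$. For every $w$, differentiation gives
\begin{equation}\label{deriv}
\partial_aQ_{a,b}(w)=\|v\|^2\;,\qquad\partial_bQ_{a,b}(w)=-\int_Dn|u|^2\;.
\end{equation}
By unique continuation and compactness, $\|w\|\le C\min(\|u\|,\|v\|)$, locally uniformly in $(a,b)$.

Let $\mu_1\le\mu_2\le\dots$ be the eigenvalues of $Q_{a,b}$ in $L^2(D)$. By the min-max principle they are locally Lipschitz, increasing in $a$ and decreasing in $b$, with rates locally bounded from below. Hence $\{\mu_j=0\}$ is the graph of a locally Lipschitz, strictly increasing function $a=a_j(b)$, defined on an open set. We have $a_j\ge a_{j+1}$ where both are defined. By Lemma \ref{Weyl}, the function $\kappa(a,b)=\ind Q_{a,b}$ satisfies
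\begin{equation}\label{kappa}
\kappa(ra,rb)\sim r^{d/2}c_d\int_D\big((bn)^{d/2}-a^{d/2}\big)\,dx\;,\quad r\to\infty\;.
\end{equation}
If $a/b$ stays in a compact subset of $]0,n_0[$, then $\kappa(a,b)\le Cb^{d/2}$, and $\kappa(a,b)=0$ for small $b$.

Call $b$ regular if all the $a_j$ defined at $b$ are differentiable there. Almost every $b$ is regular. Since the graphs are ordered, those which meet above a regular $b$ have the same slope. The derivatives of the vanishing $\mu_j$ in the tangent direction are therefore zero. These derivatives are the eigenvalues of the derivative of $Q$ restricted to the kernel \cite{Ka}. So (\ref{deriv}) gives
\begin{equation}\label{theta}
\vartheta_j(b):=\frac{b\,a_j'(b)}{a_j(b)}=\frac{b\int_Dn|u|^2}{a_j(b)\,\|v\|^2}
\end{equation}
for every $w\ne0$ in the kernel of $Q_{a_j(b),b}$.

\paragraph{The mean number of real eigenvalues.}
Let $I=[t_1,t_2]$ with $t_1>1/n_0$. Write $\Nre(r,t)$ for the counting function of the index $tn$, and put
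$$
E_j(r)=\{b:\ a_j(b)\le r,\ b/a_j(b)\in I\}\;.
$$
\begin{lemma}\label{mean}
We have
$$
\int_I\Nre(r,t)\frac{dt}t=\sum_j\int_{E_j(r)}|1-\vartheta_j(b)|\frac{db}b\;.
$$
\end{lemma}
{\bf Proof}.\\
The real eigenvalues of the index $tn$ correspond to the intersections of the ray $b=ta$ with the graphs. The function $\log(b/a_j(b))$ is locally Lipschitz, with derivative $(1-\vartheta_j)/b$. It maps the non regular points and its critical points to a null set. So for almost every $t$, each intersection lies above a regular $b$ and has $\vartheta_j\neq1$. At such a point, (\ref{deriv}) and (\ref{theta}) show that on the kernel
$$
\frac d{d\lambda}Q_{\lambda,t\lambda}(w)=(1-\vartheta_j)\|v\|^2\;.
$$
This form is definite, so there is no Jordan chain. The multiplicity of the eigenvalue is then the number of graphs through the point. The lemma is now the area formula for the functions $\log(b/a_j(b))$.\hfill$\Box$

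\paragraph{Freezing one parameter.}
Fix $b$. Let $H_b$ be the operator $-\Delta$ in $L^2(D)$ with domain
$$
\{v:\ \mbox{there is } u\in L^2(D)\mbox{ with }(\Delta+bn)u=0\mbox{ and }u-v\in H^2_0(D)\}\;.
$$
This domain contains $H^2_0(D)$.
\begin{lemma}\label{sa}
$H_b$ is selfadjoint. Its spectrum in $]0,n_0b[$ consists of the eigenvalues $a_j(b)$, and the eigenfunctions are the functions $v$ associated with the kernel of $Q_{a_j(b),b}$.
\end{lemma}
{\bf Proof}.\\
The expression $\langle\Delta f,g\rangle-\langle f,\Delta g\rangle$ does not change when elements of $H^2_0(D)$ are added to $f$ and $g$. It vanishes when $f$ and $g$ solve $(\Delta+bn)u=0$. Hence $H_b$ is symmetric.

Let $a\in]0,n_0b[$ be different from all the $a_j(b)$, and let $f\in L^2(D)$. By the Fredholm alternative there is $w\in H^2_0(D)$ such that
$$
Q_{a,b}(w,\phi)=\int_D\frac{f\,(\Delta+bn)\bar\phi}{bn-a}\quad\mbox{for all }\phi\in H^2_0(D)\;.
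$$
This says that $u=(f-(\Delta+a)w)/(bn-a)$ solves $(\Delta+bn)u=0$. Then $v=u-w$ satisfies $(H_b-a)v=f$. So $H_b-a$ is onto, which implies that $H_b$ is selfadjoint and that $a$ is in its resolvent set. The remaining points $a_j(b)$ are isolated, and the eigenfunctions are identified by (\ref{uv}).\hfill$\Box$

\paragraph{Local scaling.}
Choose coordinates in which $D$ is given by $x_d<\varphi(x')$ in a cylinder around some boundary point. Let $\chi\ge0$ be smooth, compactly supported in the cylinder and positive at that point. The vector field $X=\chi\,\partial_{x_d}$ satisfies
\begin{equation}\label{field}
e^{-sX}(D)\subset D\ \mbox{ for }s\ge0\;,\qquad\int_D\dv X=\int\chi(x',\varphi(x'))\,dx'>0\;.
\end{equation}
Put $Y=X+\frac12\dv X$ and $P=[\Delta,Y]$. The operator $P$ is symmetric, of order two, with principal part $2\sum_{k,l}(\partial_kX_l)\partial_k\partial_l$.
\begin{lemma}\label{local}
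If $w$ is in the kernel of $Q_{a,b}$, then
$$
-\langle Pw,w\rangle\le-2\re\langle Pw,u\rangle+b\int_D(Xn)|u|^2\;.
$$
\end{lemma}
{\bf Proof}.\\
The group $e^{sY}$ is unitary on $L^2(\R^d)$, and by (\ref{field}) it maps $H^2_0(D)$ into itself for $s\ge0$. As in (\ref{garding}), we have $Q_{a,b}(e^{sY}w)\ge-Cs^2$. Now $Q_{a,b}(e^{sY}w)$ is obtained from $Q_{a,b}(w)$ by replacing $\Delta$ by $e^{-sY}\Delta e^{sY}$ and $n$ by $n\circ e^{-sX}$. Its derivative at $s=0$ is therefore
$$
-2\re\langle Pw,u\rangle+b\int_D(Xn)|u|^2+\langle Pw,w\rangle\;,
$$
and this must be non negative.\hfill$\Box$

\section{Application of the criterion to general media}

If we replace $|1-\vartheta_j|$ by $1+\vartheta_j$ in Lemma \ref{mean}, we shall recover exactly the constant $W_+$. So we must show that a positive proportion of the slopes $\vartheta_j$ stay away from zero.

\begin{lemma}\label{key}
Let $0<\alpha_0<\beta_0<n_0$. There is $\varepsilon>0$ with the following property. For every $\alpha<\beta$ in $[\alpha_0,\beta_0]$ and every sufficiently large regular $b$,
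$$
\sum_{\alpha b<a_j(b)\le\beta b}\min(1,\vartheta_j(b))\ge\varepsilon^3M\;,\qquad M=c_d|D|\,(\beta^{d/2}-\alpha^{d/2})\,b^{d/2}\;.
$$
\end{lemma}
{\bf Proof}.\\
Put $h=b^{-1/2}$ and let $0<\varepsilon<1$. The constants $C$ below do not depend on $\alpha$, $\beta$, $\varepsilon$ or $h$. The terms $o(\cdot)$ refer to $h\to0$ with the other quantities fixed. Functions on $D$ are extended by zero.

Let $\Pi$ be the spectral projector of $H_b$ for $]\alpha b,\beta b]$. By Lemma \ref{sa} and (\ref{kappa}), its rank is $M+o(M)$. Choose an orthonormal basis of eigenfunctions $v_j$ of its range, with associated functions $u_j$ and $w_j$. Choose $\zeta\in C_0^\infty(\R^d)$ equal to $1$ for $|\xi|^2\le\beta_0+1$. We shall estimate in two ways the trace of $G\Pi$, where $G$ is the uniformly bounded operator
$$
G=2\sum_{k,l}(\partial_kX_l)(x)\,(hD_k)(hD_l)\,\zeta(hD)\;,\qquad D_k=-i\partial_k\;.
$$

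\emph{Lower bound.} Let $\psi\in C_0^\infty(D)$ satisfy $0\le\psi\le1$ and $\int_D(1-\psi^2)\le\varepsilon|D|$. Put
$$
S=\{\alpha<|\xi|^2<\beta\}\;,\quad T=\psi\,1_S(hD)\;,\quad R=TT^*\;,\quad g_\xi=\psi\,e^{ix\cdot\xi/h}\;.
$$
Then $0\le R\le I$ and $R=(2\pi h)^{-d}\int_S\langle\cdot,g_\xi\rangle g_\xi\,d\xi$. In particular $(1-\varepsilon)M\le\Tr R\le M$.

We have $\|(h^2H_b-|\xi|^2)g_\xi\|=O(h)$. By the spectral theorem, $(I-\Pi)g_\xi\to0$ for every $\xi\in S$. By dominated convergence,
$$
\|(I-\Pi)T\|_{HS}^2=\Tr\,(I-\Pi)R=o(M)\;.
$$
We now write
$$
\Pi-R=\Pi(I-R)\Pi-\Pi R(I-\Pi)-(I-\Pi)R\;.
$$
The first term is non negative. By cyclicity its trace is
$$
\Tr\Pi-\Tr R+\Tr\,(I-\Pi)R\le\varepsilon M+o(M)\;.
$$
By the Cauchy-Schwarz inequality, each of the other two terms has trace norm at most $\|T\|_{HS}\|(I-\Pi)T\|_{HS}=o(M)$. So the trace norm of $\Pi-R$ is at most $\varepsilon M+o(M)$. Moreover, since $S$ is invariant under rotations,
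$$
(2\pi h)^d\Tr GR=\int_S\langle Gg_\xi,g_\xi\rangle\,d\xi\longrightarrow\frac2d\int_S|\xi|^2d\xi\int_D\psi^2\dv X\;.
$$
With $c_0=\frac{2\alpha_0}{d|D|}\int_D\dv X$, which is positive by (\ref{field}), we obtain
\begin{equation}\label{lower}
\re\Tr G\Pi\ge(c_0-C\varepsilon-o(1))M\;.
\end{equation}

\emph{Upper bound.} Consider an index $j$ with $\|u_j\|\le\varepsilon$. By (\ref{uv}),
$$
\|w_j+v_j\|\le\varepsilon\;,\qquad\|h^2(\Delta+a_j)w_j\|\le C\varepsilon\;.
$$
Hence $w_j$ and its first two derivatives, weighted by $h$ and $h^2$, are bounded in $L^2(\R^d)$. On the support of $1-\zeta$ we have $|\xi|^2\le C(|\xi|^2-h^2a_j)$. It follows that
$$
\|(G+h^2P)w_j\|\le C(\varepsilon+h)\;.
$$
Lemma \ref{local} gives $-h^2\langle Pw_j,w_j\rangle\le C\varepsilon$. Therefore $\re\langle Gv_j,v_j\rangle\le C(\varepsilon+h)$. For the other indices we only use $|\langle Gv_j,v_j\rangle|\le C$. If there are at most $\varepsilon M$ of those, then
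\begin{equation}\label{upper}
\re\Tr G\Pi\le(C\varepsilon+o(1))M\;.
\end{equation}

We fix $\varepsilon$ so small that (\ref{lower}) and (\ref{upper}) are incompatible for small $h$. This choice does not depend on $\alpha$ and $\beta$. For large $b$ there are then more than $\varepsilon M$ indices with $\|u_j\|>\varepsilon$. For each of them, (\ref{theta}) and $a_j<n_0b$ give $\vartheta_j\ge\varepsilon^2$.\hfill$\Box$\\

We can now count the real eigenvalues. Fix a compact interval $I_0\subset]1/n_0,\infty[$, and let $I=[t_1,t_2]\subset I_0$. In Lemma \ref{mean} we write
$$
|1-\vartheta_j|=1+\vartheta_j-2\min(1,\vartheta_j)
$$
and treat the three terms separately. For the first, (\ref{kappa}) and dominated convergence give
\begin{align*}
\sum_j\int_{E_j(r)}\frac{db}b&=\int_0^{t_2r}\big[\kappa(b/t_2,b)-\kappa(\min(b/t_1,r),b)\big]\frac{db}b\\
&\sim r^{d/2}c_d|D|\int_I\frac{dt}t\;.
\end{align*}
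For the second, the change of variable $a=a_j(b)$ gives
\begin{align*}
\sum_j\int_{E_j(r)}\vartheta_j\frac{db}b&=\int_0^r\big[\kappa(a,t_2a)-\kappa(a,t_1a)\big]\frac{da}a\\
&\sim r^{d/2}c_d\int_I\int_D(tn)^{d/2}dx\,\frac{dt}t\;.
\end{align*}
For the third, we keep only the values $b\le t_1r$ and apply Lemma \ref{key} with $\alpha=1/t_2$ and $\beta=1/t_1$:
\begin{align*}
\liminf_{r\to\infty}r^{-d/2}\sum_j\int_{E_j(r)}\min(1,\vartheta_j)\frac{db}b&\ge\frac2d\,\varepsilon^3c_d|D|\big(1-(t_1/t_2)^{d/2}\big)\\
&\ge\delta\int_I\frac{dt}t\;.
\end{align*}
Here $\delta>0$ depends on $I_0$ but not on $I$. Altogether,
$$
\limsup_{r\to\infty}r^{-d/2}\int_I\Nre(r,t)\frac{dt}t\le\int_I\big(W_+(tn)-2\delta\big)\frac{dt}t\;.
$$
The first two terms also show that $\int_I\Nre(r,t)\,dt/t\le Cr^{d/2}$ for all $r$.

Let $\Sigma(\tau,t)$ be the quantity (\ref{Sigma}) for the index $tn$. By the theorems of Fubini and Fatou,
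$$
\int_I\liminf_{\tau\to\infty}\Sigma(\tau,t)\frac{dt}t\le\gamma\int_I\big(W_+(tn)-2\delta\big)\frac{dt}t\;.
$$
This holds for every interval $I\subset I_0$. Lebesgue's differentiation theorem gives, for almost every $t\in I_0$,
$$
\liminf_{\tau\to\infty}\Sigma(\tau,t)\le\gamma\big(W_+(tn)-2\delta\big)\;.
$$
Since $I_0$ is arbitrary, Corollary \ref{criterion} yields our main result.

\begin{theorem}\label{ThGen}
Let $D\subset\R^d$ be a bounded Lipschitz domain and let $n\in C^1(\overline D)$ be positive. For almost every $t>1/\min n$, the problem (\ref{itp}) with index $tn$ has infinitely many non-real eigenvalues. More precisely,
$$
\limsup_{r\to\infty}r^{-d/2}\Nnr(r)>0\;.
$$
\end{theorem}

\section{Consequences for homogeneous media}

When $n$ is constant, exchanging $u$ and $v$ replaces $(n,\lambda)$ by $(1/n,n\lambda)$. So Theorems \ref{ThStar} and \ref{ThGen} also cover constant indices smaller than one.

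\begin{proposition}
The problem (\ref{itp}) with a constant index $n>0$, $n\ne1$, has infinitely many non-real eigenvalues
\begin{itemize}
\item for almost every $n$, if $D$ is any bounded Lipschitz domain;
\item for all but countably many $n$, if $D$ is convex;
\item for every $n$, if $D$ is a convex polygon.
\end{itemize}
\end{proposition}

For a smooth convex domain and $n>1$ outside this countable set, Theorem \ref{ThStar} says that the number of conjugate pairs is equivalent to the Dirichlet counting function $c_d|D|r^{d/2}$. This is the count that the correspondence conjectured in \cite{PK} predicts.

\begin{remark}
Exceptional indices do occur in dimension one. Take $D=]-1,1[$ and $n=9$. Separating even and odd solutions, we find that the eigenvalues are the squares of the non zero roots of
$$
\sin4k\pm2\sin2k=2\sin2k\,(\cos2k\pm1)\;,
$$
and these are all real. Our arguments for Theorem \ref{ThGen} do not distinguish $d=1$ from $d\ge2$, so removing the null set for $d\ge2$ would need a further idea. We have not treated variable indices for which $n-1$ is negative or changes sign.
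\end{remark}

\appendix
\section{Weyl's law for the index of a form}

The following result is classical, see for example \cite{BS}. We recall the proof in the form that we use.

\begin{lemma}\label{Weyl}
Let $q_0,q_1,q_2$ be real continuous functions on $\overline D$, with $q_2>0$. Consider on $H^2_0(D)$ the form
$$
q_h(w)=\int_Dq_2|h^2\Delta w|^2+q_1\re(h^2\Delta w\;\bar w)+q_0|w|^2\;,
$$
and put $q(x,\xi)=q_2|\xi|^4-q_1|\xi|^2+q_0$. Then
$$
\lim_{h\to0}(2\pi h)^d\ind q_h=|\{(x,\xi)\in D\times\R^d:\ q(x,\xi)<0\}|\;.
$$
\end{lemma}
{\bf Proof}.\\
Extend the coefficients continuously and fix a small $\eta>0$. Take a grid of cubes, with centres $x_i$, so fine that the coefficients vary by at most $\eta$ on each doubled cube meeting $D$.

For the upper bound, enlarge the cubes meeting $D$ by the factor $1+\eta$. Take a smooth partition $\sum\chi_i^2=1$ on $\overline D$ subordinate to them. The commutators are $O(h)$, so for small $h$
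$$
q_h(w)\ge\sum_i\big\langle\big(q(x_i,hD)-C\eta(1+|hD|^4)\big)\chi_iw,\chi_iw\big\rangle\;.
$$
Regard $\chi_iw$ as a periodic function on its cube. Then $\ind q_h$ is at most the total number of Fourier modes at which these symbols are negative.

For the lower bound, consider a cube contained in $D$. Let $E$ be the span of the Fourier modes $\xi$ of this cube with $q(x_i,h\xi)\le-\sqrt\eta$. Let $0\le\chi\le1$ be smooth, compactly supported in the cube, and equal to $1$ outside a fraction $\eta^3$ of it. The square of the Hilbert-Schmidt norm of $1-\chi^2$ on $E$ is at most $\eta^3\dim E$. Hence $\|(1-\chi^2)f\|\le\eta\|f\|$ on a subspace of $E$ of codimension at most $\eta\dim E$. On this subspace
$$
q_h(\chi f)\le(-\sqrt\eta+C\eta+O(h))\|f\|^2\;,
$$
so $q_h$ is negative definite on its image under $\chi$. Different cubes give functions with disjoint supports.

We let $h$, and then $\eta$ and the mesh of the grid, tend to zero. The two bounds have the same limit, because $\partial D$ and $\{q=0\}$ have measure zero.\hfill$\Box$

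\end{document}
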